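\documentclass{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\ra}{\rightarrow}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\gc}{\mathsf{c}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\TV}{\textnormal{\tiny TV}}
\newcommand{\KL}{\mathrm{KL}}

\begin{document}

\title[Cutoffs for random Clifford circuits]{Cutoffs from arbitrary initial distributions for random Clifford circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
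We determine the total variation mixing time of random all-to-all Clifford circuits on $n$ qubits from an arbitrary initial distribution. To first order, each entangling gate erases $\log_2n$ bits of information about the initial state, whatever form that information takes. With uniform two-qubit gates, the walk on the Clifford group has a cutoff at $20n^2/(9\log_2n)$ gates. As applications, we obtain cutoffs on all large homogeneous spaces of the group, including stabilizer states and stabilizer codes.
\end{abstract}

\maketitle

\section{Introduction}

Let $(\Omega,K,\pi)$ be an irreducible finite Markov chain. For an initial distribution $\mu$, set
\[
 d_{\TV}(\mu,m)=\|\mu K^m-\pi\|_{\TV},\quad T_{\TV}(\mu,\epsilon)=\inf\{m\ge0\,|\,d_{\TV}(\mu,m)\le\epsilon\},
\]
and write $T_{\TV}(\epsilon)$ for the maximum over $\mu$. A family of chains has a cutoff if $T_{\TV}(\epsilon)/T_{\TV}(\epsilon')\ra1$ for all $\epsilon,\epsilon'\in(0,1)$. For birth and death chains, the spectrum decides whether there is a cutoff \cite{DLP10,CSal13}. On a large noncommutative group the spectrum is usually out of reach, but counting always gives a lower bound: the walk cannot mix before it has produced the entropy that $\mu$ lacks. We show that, for random Clifford circuits, this bound is sharp from every initial distribution.

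Let $V=V_1\oplus\cdots\oplus V_n$, where each $V_i=\F^2$ carries its symplectic form, and let $G=\mathrm{Sp}(V)$. This is the Clifford group on $n$ qubits modulo Pauli operators and phases, and $\log|G|=2n^2+O(n)$. All logarithms written $\log$ are in base $2$. The indices $i$ are called sites. Set
\[
 \cL=\mathrm{Sp}(V_1)\times\cdots\times\mathrm{Sp}(V_n),\quad \cW=\cL\rtimes S_n,
\]
where $S_n$ permutes the sites. For $u,v\in V$ with $\langle u,v\rangle=0$, define $\gc_{u,v}\in G$ by
\[
 \gc_{u,v}(y)=y+\langle y,u\rangle v+\langle y,v\rangle u.
\]
If $u,v$ are nonzero vectors at two different sites, we call $\gc_{u,v}$ an \emph{elementary gate}. These are the conjugates of the CNOT gate under $\cW$.

When $n=2$, each of the $720$ elements of $G$ is uniquely a product $\sigma\ell\gc$, where $\sigma\in S_2$, $\ell\in\cL$, and $\gc$ is the identity or one of the nine elementary gates. There are four double cosets of $\cL$, according to whether $\sigma$ and $\gc$ are trivial. Fix a probability $\nu$ on $\mathrm{Sp}_4(\F)$ that is constant on these double cosets, and set
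\[
 p=\nu(\gc\ne1),\quad p_0=\nu(\gc\ne1,\ \sigma=1).
\]
Thus $p$ is the probability that a gate is entangling. We assume throughout that $p_0>0$. The uniform distribution has $p=9/10$, and the CNOT gate dressed with uniform one-qubit gates has $p=1$.

One step of the walk $K$ chooses a uniform pair of sites and multiplies on the left by a gate of law $\nu$ acting on that pair. The stationary distribution $\pi$ is uniform on $G$.

\begin{thm}\label{t-group}
The random Clifford circuit has a total variation cutoff. For all $\epsilon\in(0,1)$,
\[
 T_{\TV}(\epsilon)=\frac{2n^2}{p\log n}\left(1+O\left(\frac{\log\log n}{\log n}\right)\right).
\]
\end{thm}

This is the case of a point mass in our main result.

\begin{thm}\label{t-main}
Fix $\kappa\ge2$ and $\epsilon\in(0,1)$. There is $C=C(\nu,\kappa,\epsilon)$ such that the following holds for $n\ge C$, for any probability $\mu$ on $G$ with density $f=\mu/\pi$, and for any $x\ge0$.
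\begin{itemize}
\item[(1)] If $\displaystyle m\ge\Big(1+\frac{C\log\log n}{\log n}\Big)\frac{x}{p\log n}+\frac{n^2}{(\log n)^\kappa}$, then
\[
 d_{\TV}(\mu,m)\le\mu(f>2^x)+\epsilon.
\]
\item[(2)] If $\displaystyle 0\le m\le\Big(1-\frac{C}{\log n}\Big)\frac{x}{p\log n}-\frac{n^2}{(\log n)^\kappa}$, then
\[
 d_{\TV}(\mu,m)\ge\mu(f>2^x)-\epsilon.
\]
\end{itemize}
\end{thm}

In particular, to first order, the time needed to mix from a uniform point of a set depends only on the size of the set. Taking the set to be a subgroup gives the next theorem.

\begin{thm}\label{t-hom}
For each $n$, let $G$ act transitively on a set $\Omega_n$. Assume that $\log|\Omega_n|\ge n^2/(\log n)^a$ for some fixed $a$ and all large $n$. Then the induced walk on $\Omega_n$ has a total variation cutoff at time $\log|\Omega_n|/(p\log n)$.
\end{thm}

To our knowledge, even the order of magnitude in Theorem \ref{t-group} is new. Much is known about the action of these circuits on a bounded number of vectors, which governs design and coding properties; see \cite{HL09,BF13,AGHS26}. Polynomial spectral gap bounds on the whole group appear in \cite{CHHLMT}, and the asymptotically optimal depth of deterministic circuits is found in \cite{Depth26}. The closest chain in the literature is the walk on $\mathrm{GL}_n(\F)$ by elementary row operations, introduced by Diaconis and Saloff-Coste \cite{DS96}. Kassabov \cite{K05} proved that its relaxation time is $O(n)$, and Ben-Hamou \cite{BH25} that its mixing time is $O(n^2\log n)$, against a counting bound of order $n^2/\log n$. See \cite{PS26,BO26} for its columns and for other prime fields.

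Cutoff at an entropic time is familiar from expander graphs \cite{LP16,O20}, where it follows from a sharp spectral bound. No such bound is available here. Moreover, the entropy produced by a single step can be small for a distribution concentrated on a tiny set, if that set is aligned with the sites. Our approach is to compare the walk with a large block of commuting gates that the walk itself never performs. The entropy produced by such a block is bounded by the instantaneous entropy production of the walk. We then conjugate the block by a short piece of the walk, which destroys any alignment. The cost of the conjugation is negligible because it is shared by all gates in the block. This sharing is suggested by the ``Four Russians'' synthesis of linear circuits \cite{PMH08}. What remains is Fourier analysis on an abelian subgroup.

Section 2 collects the basic inequalities and proves the lower bound. Section 3 contains the comparison argument and the upper bound. Section 4 treats homogeneous spaces and limit profiles.

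\section{Entropy, spectral gap and counting}

Set $L=\log n$. The letters $c,C$ denote positive constants that depend only on $\nu,\kappa,\epsilon$ and may change from line to line, and $n$ is assumed large. We write $\mu_t=\mu e^{-nt(I-K)}$ for the law at time $t$ when gates arrive at rate $n$, and $f_t$ for its density.

For a subgroup $\Gamma$, let $P_\Gamma$ denote averaging over left multiplication by $\Gamma$. We say that $\mu$ is $\Gamma$-invariant if $P_\Gamma\mu=\mu$. The law of one step is symmetric and invariant under conjugation by $\cW$. Hence $K$ is self-adjoint and commutes with $P_\cL$ and $P_\cW$.

Let $H$ be the Shannon entropy and $\KL$ the relative entropy. The \emph{deficiency} of $\mu$ is
\[
 D(\mu)=\KL(\mu\|\pi)=\log|G|-H(\mu).
\]
If $X$ has law $\mu$ and $h$ is an independent random element of $G$, set
\[
 I_\mu(h)=H(hX)-H(X)\ge0.
\]
This is the mutual information between $h$ and $hX$. For a subgroup $\Gamma$, set
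\[
 \Delta_\mu(y,\Gamma)=\log\frac{f(y)}{P_\Gamma f(y)},\quad \delta_\mu(\Gamma)=\E\Delta_\mu(X,\Gamma)=H(P_\Gamma\mu)-H(\mu).
\]
The quantity $\delta_\mu(\Gamma)$ is increasing in $\Gamma$ and at most $\log|\Gamma|$.

The first lemma is standard. Part (1) goes back to Kaimanovich and Vershik \cite{KV83}.

\begin{lem}\label{l-ent}
\begin{itemize}
\item[(1)] If $h_1,h_2$ are independent and take values in the same abelian subgroup, then $I_\mu(h_1)\le I_\mu(h_1h_2)\le I_\mu(h_1)+I_\mu(h_2)$.
\item[(2)] $I_\mu(h)$ is concave in the law of $h$.
\item[(3)] If $\mu=\sum_js_j\mu^j$ is a mixture, then $I_\mu(h)\ge\sum_js_jI_{\mu^j}(h)-H(s)$.
\item[(4)] $I_\mu(h)\le\sum_g\PP(h=g)\KL(g\mu\|\mu)$.
\end{itemize}
\end{lem}
\begin{proof}
Since $h_1h_2X=h_2(h_1X)$, we have $H(h_1h_2X)\ge H(h_1X)$. The difference $I_\mu(h_1h_2)-I_\mu(h_2)$ is the mutual information between $h_1$ and $h_2(h_1X)$, which is at most $I_\mu(h_1)$ by data processing. This proves (1). Parts (2) and (3) follow from the concavity of $H$ and from $H(\mu)\le\sum_js_jH(\mu^j)+H(s)$. For (4), use $H(hX)\le-\E\log\mu(hX)$.
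\end{proof}

\begin{lem}\label{l-path}
Let $\Gamma_1,\dots,\Gamma_r$ be possibly random subgroups and, given them, let $h_j$ be independent and uniform on $\Gamma_j$. If the law $\rho$ of $h_r\cdots h_1$ satisfies $\rho\le2^y\pi$, then
\[
 D(\mu)\le y+\E\sum_{j=1}^r\delta_\mu(\Gamma_j).
\]
\end{lem}
\begin{proof}
Given the subgroups, draw $Y_0$ from $\mu$, and draw $Y_j$ from $\mu$ conditioned on the coset $\Gamma_jY_{j-1}$. Every $Y_j$ has law $\mu$. By the chain rule, the relative entropy of this path with respect to the path $(h_j\cdots h_1Y_0)_j$ is $\sum_j\delta_\mu(\Gamma_j)$. Keeping only the endpoint and using convexity gives $\KL(\mu\|\rho*\mu)\le\E\sum_j\delta_\mu(\Gamma_j)$. As $\rho*\mu\le2^y\pi$, the left side is at least $D(\mu)-y$.
\end{proof}

Fix a basis $\sX_i,\sZ_i$ of each $V_i$. The gates $\gc_{\sX_j,\sZ_i}$, $i\ne j$, are the elementary matrices of a subgroup $\cM\cong\mathrm{GL}_n(\F)$. We use two published results.
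\begin{itemize}
\item[(a)] The walk on $\mathrm{GL}_n(\F)$ driven by a uniform elementary matrix has spectral gap at least $c/n$. See \cite[Section 3.2]{K05}, and \cite{BH25} for this formulation.
\item[(b)] Every element of $G$ is a product of five elements of $\cM$ and some elements of $\cL$. This follows from the canonical form in \cite[Theorem 8]{AG04}.
\end{itemize}

\begin{lem}\label{l-gap}
On $\cL$-invariant functions of mean zero, the spectrum of $K$ lies in $[-1+c,1-c/n]$. Consequently, if $\mu$ is $\cL$-invariant, then for all $x\ge0$,
\[
 d_{\TV}(\mu,m)\le\mu(f>2^x)+2^{x/2}e^{-cm/n},\quad \|\mu_t-\pi\|_{\TV}\le\mu(f>2^x)+2^{x/2}e^{-ct}.
\]
\end{lem}
\begin{proof}
Let $F$ be $\cL$-invariant. The $\mathrm{L}^2(\pi)$ norm $\|\ell\gc F-F\|$ is the same for all $\ell\in\cL$ and all nine elementary gates $\gc$ on a given pair. So (a), applied on each coset of $\cM$, gives $\|F-P_\cM F\|^2\le Cn\langle(I-K)F,F\rangle$. By (b), $\|gF-F\|\le10\|F-P_\cM F\|$ for all $g\in G$. Averaging over $g$ gives the gap.

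If $u,u'$ are distinct nonzero vectors at one site and $v$ is a nonzero vector at another, then $\gc_{u,v}\gc_{u',v}\in\cL\gc_{u+u',v}$. Hence $\nu^{*3}(1)>0$, and the spectrum of convolution by $\nu$ is bounded away from $-1$. The same holds for $K$, which is an average of such operators. For the last assertion, apply the spectral bound to $f\mathbf 1_{f\le2^x}$.
\end{proof}

The next lemma explains why an entangling gate contributes only $\log n$ bits, although there are of order $n^2$ gates to choose from.

\begin{lem}\label{l-count}
For $t\ge L$, there is a set $S_t=\cW S_t\subset G$ with
\[
 \log|S_t|\le pnt(L+C)+CnL
\]
such that, with probability at least $1-CL/n$, the product of the gates arriving in $[0,s]$ lies in $S_t$ for all $s\le t$.
\end{lem}
\begin{proof}
By Chebyshev's inequality, at most $m=\lfloor(1+1/L)pnt\rfloor$ gates in $[0,t]$ are entangling, except with probability $CL/n$. Call a time-ordered sequence of gates a chain if consecutive gates share a site. Each site is hit at rate $2$, so the expected number of chains of length $r=\lceil30t\rceil$ is at most $n(4t)^r/r!\le1/n$.

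In the absence of such a chain, the gates can be arranged in at most $r$ layers, each consisting of gates on disjoint pairs. Move all factors from $\cW$ to the left. This writes the product as an element of $\cW$ times at most $r$ layers of disjoint elementary gates, with at most $m$ gates in all. There are fewer than $5n^2$ elementary gates, so the number of such expressions is at most $|\cW|(5en^2r/m)^m\le|\cW|(Cn)^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}(2)]
Let $S=\{f>2^x\}$, so that $\pi(S)\le2^{-x}$, and let $t=(1+1/L)m/n+L$. With probability $1-o(1)$, at least $m$ gates arrive by time $t$. Hence $\mu K^m(S_tS)\ge\mu(S)-o(1)$. The assumption on $m$ gives $\log|S_t|\le x-L$, and so $\pi(S_tS)\le1/n$.
\end{proof}

\section{Comparison with commuting gates}

Throughout this section, $b=\lceil L^{\kappa+1}\rceil$. In particular $b\ge L^3$ and $\log b=O(\log L)$. Set
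\begin{gather*}
 D_2=\frac{n^2}{b^6},\quad D_1=\frac{n^2}{b^7},\quad D_0=\frac{n^2}{b^8},\quad \Delta_0=\frac{n^2}{b^{12}},\\
 \alpha=b^{-13},\quad k=\Big\lfloor\frac n{b^{32}}\Big\rfloor,\quad\tau=\frac3{4p}\ln(b^{15}).
\end{gather*}
The exponents are not optimized.

\subsection{The cutoff time}

The upper bound rests on two propositions. The first says that the walk produces entropy at the maximal rate as long as its density is large. The second removes the remaining deficiency in negligible time.

\begin{prop}\label{p-large}
Let $\mu$ be $\cW$-invariant and set $\theta(t)=\mu_t(f_t\ge2^{D_0})$. Then
\[
 \int_0^\infty\Big(\theta(t)-\frac{C\log L}{L}\Big)_+dt\le\Big(1+\frac1L\Big)\frac{D(\mu)}{pnL}.
\]
\end{prop}

\begin{prop}\label{p-small}
Let $\mu$ be $\cL$-invariant with $f\le2^{D_1}$. Then $D(\mu_t)\le20n/b$ for $t\ge Cn/b$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t-main}(1)]
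It suffices to obtain a constant multiple of $\epsilon$ as the error, and we may assume $\epsilon<1/2$. Conditioning $\mu$ on $\{f\le2^x\}$, when this set has mass at least $\epsilon$, increases $x$ by at most $\log(1/\epsilon)$. So we may assume that $f\le2^x$ everywhere and that $x\le\log|G|$. Let $\mu'=P_\cL\mu$. We first prove that
\begin{equation}\label{eq-cont}
 \|\mu'_{t}-\pi\|_{\TV}\le3\epsilon\quad\text{for }t=\Big(1+\frac{C\log L}L\Big)\frac x{pnL}+\frac{Cn}b.
\end{equation}

Suppose that $x\le D_1$. By Proposition \ref{p-small}, the deficiency is at most $20n/b$ at time $Cn/b$. For any law with density $F$, the mean of $(\log F)_+$ under that law exceeds the deficiency by at most $1$. Hence the density at this time is at most $2^{21n/(\epsilon b)}$ outside a set of mass $\epsilon$. By Lemma \ref{l-gap}, the distance is at most $2\epsilon$ after a further time $Cn/b$.

Suppose that $x>D_1$. The measure $\mu$ is a mixture of uniform measures on sets of size $\lfloor2^{-x}|G|\rfloor$. Increasing $x$ by at most $1$, we may therefore assume that $\mu$ is uniform on a set $S$ with $\pi(S)=2^{-x}$. Let $\tilde\mu=P_\cW\mu$, so that $D(\tilde\mu)\le x$, and define $\theta$ from $\tilde\mu$. Put
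\[
 t_*=\frac x{pnL},\quad t_-=\Big(1-\frac CL\Big)t_*,
\]
with $C$ large enough that $\log|S_{t_-}|\le x-2D_0$. By Lemma \ref{l-count}, for $t\le t_-$,
\[
 \theta(t)\ge\tilde\mu_t(S_{t_-}S)-2^{D_0}\pi(S_{t_-}S)\ge1-1/L.
\]
Subtracting the contribution of $[0,t_-]$ in Proposition \ref{p-large} gives
\[
 \int_{t_-}^\infty\Big(\theta(t)-\frac{C\log L}L\Big)_+dt\le\frac{C\log L}L\,t_*.
\]
Hence $\theta(t_1)\le\epsilon$ for some $t_1\le(1+C\log L/L)t_*$.

Since $\tilde\mu_{t_1}=P_\cW\mu'_{t_1}$, the $\cW$-invariant set on which $\tilde\mu_{t_1}<2^{D_0}\pi$ has mass at least $1-\epsilon$ under $\mu'_{t_1}$. Conditioned on this set, $\mu'_{t_1}$ is $\cL$-invariant and has density at most $2|\cW|2^{D_0}\le2^{D_1}$. The previous case now gives (\ref{eq-cont}).

We pass to discrete time. Let $t$ be as in (\ref{eq-cont}) and let $E=\{\mu'_t>2\pi\}$, so that $\mu'_t(E)\le6\epsilon$. The measure $\mu'_t$ is a Poisson mixture of the measures $\mu'K^m$, with mean $nt\le n^2$. The integers $m\le nt+n^{3/2}$ with Poisson weight at least $n^{-3}$ have total weight at least $1/2$. One of them satisfies $\mu'K^m(E)\le12\epsilon$, and $\mu'K^m\le2n^3\pi$ outside $E$. By Lemma \ref{l-gap}, the distance is at most $13\epsilon$ after $CnL$ further steps.

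Finally, condition on the sequence of pairs. If every site is used, the law of the circuit is invariant under right multiplication by $\cL$, because the first gate at site $i$ absorbs $\mathrm{Sp}(V_i)$. Thus
\[
 \|\mu K^m-\mu'K^m\|_{\TV}\le n(1-2/n)^m.
\]
Since $Cn^2/b+n^{3/2}+CnL=o(n^2/L^\kappa)$, the proof is complete.
\end{proof}

\subsection{Blocks and frames}\label{ss-block}

Choose $2k$ distinct sites uniformly and in order, and a uniform nonzero vector at each of them. Call these vectors $a_1,\dots,a_k,a'_1,\dots,a'_k$. The elementary gates $\gc_{a_j,a'_i}$ commute.

A \emph{block} is a product $h$ of independent random factors, each equal to the identity or to some $\gc_{a_j,a'_i}$. The rule for choosing the indices $(j,i)$ may use auxiliary randomness $\omega$, given which the factors are independent, but it may not depend on $a,a'$. Let $\gamma$ be the expected number of nontrivial factors. Let $g$ be an independent product of the gates arriving in $[0,\tau]$, and set
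\[
 \Psi(\mu)=\E\,I_\mu(g^{-1}hg).
\]
Here $I_\mu$ is computed conditionally on $g,a,a',\omega$, and the expectation is over these variables.

\begin{lem}\label{l-comp}
Let $\mu$ be $\cL$-invariant. Set $p_*=p$ if $\mu$ is $\cW$-invariant, and $p_*=p_0$ otherwise. Then
\[
 \int_s^\infty\Psi(\mu_t)\,dt\le\Big(\tau+\frac\gamma{np_*}\Big)D(\mu_s),\quad\forall s\ge0.
\]
\end{lem}
\begin{proof}
Let $\mathcal J(\mu)$ be the average of $\KL(\gc\mu\|\mu)$ over all elementary gates $\gc$, and write $\mathsf H(t)=H(\mu_t)$. For $t>0$, differentiation gives $\mathsf H'(t)=n\E\,\KL(e\mu_t\|\mu_t)$, where $e$ is one step of the walk. If $w\mu_t=\mu_t$, then $\KL(w\gc\mu_t\|\mu_t)=\KL(\gc\mu_t\|\mu_t)$. Hence $\mathsf H'(t)\ge np_*\mathcal J(\mu_t)$.

Let $X$ have law $\mu_t$. Then $gX$ has law $\mu_{t+\tau}$ and is independent of $a,a',\omega$. Each $\gc_{a_j,a'_i}$ is a uniform elementary gate. By Lemma \ref{l-ent}(1) and (4),
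\[
 H(g^{-1}hgX\,|\,g,a,a',\omega)\le H(hgX\,|\,a,a',\omega)\le\mathsf H(t+\tau)+\gamma\mathcal J(\mu_{t+\tau}).
\]
Therefore
\[
 \Psi(\mu_t)\le\mathsf H(t+\tau)-\mathsf H(t)+\frac\gamma{np_*}\mathsf H'(t+\tau).
\]
Integrate over $t\ge s$, using that $\mathsf H$ is increasing and at most $\log|G|$.
\end{proof}

It remains to bound $\Psi$ from below. The conjugated block is made of the elements $\gc_{u_j,\varphi_i}$, where $u_j=g^{-1}a_j$ and $\varphi_i=g^{-1}a'_i$. The weight of a vector is the number of sites in its support. Call one of these $2k$ vectors \emph{good} if its weight lies in $[b^{14},b^{16}]$ and its support is disjoint from the supports of the others.

\begin{lem}\label{l-good}
With probability $1-O(1/L)$, each of the lists $(u_j)$ and $(\varphi_i)$ contains at least $(1-1/L)k$ good vectors, and at least $k/3$ good vectors of odd weight.
\end{lem}

A \emph{frame} is a list $(u_1,\dots,u_s;\varphi_1,\dots,\varphi_s)$ of vectors with pairwise disjoint supports. Its \emph{type} is the list of weights. The joint law of the $2k$ vectors above is $\cW$-invariant, and $\cW$ is transitive on the frames of a given type. So, if we select good vectors by a rule that depends only on weights and goodness, the resulting frame is uniform given its type.

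Uniform frames can be generated inside abelian subgroups. Split the sites uniformly into sets $B,A$ of sizes $\lceil n/2\rceil,\lfloor n/2\rfloor$, and choose independent uniform nonzero vectors $z_i\in V_i$. Let $N$ be the group generated by the gates $\gc_{z_j,z_i}$ with $j\in B$, $i\in A$. We say that $N$ \emph{covers} these gates. Identify a set of sites with its indicator vector, and also with the sum of the corresponding $z_i$. Then $N\cong\F^{B\times A}$, and $\gc_{u,\varphi}$ corresponds to $u\otimes\varphi$ for $u\subset B$ and $\varphi\subset A$. We write $N$ additively. The characters of $N$ are indexed by matrices $\Xi\in\F^{B\times A}$, and $\Xi$ takes the value $(-1)^{u^T\Xi\varphi}$ at $u\otimes\varphi$.

Given $N$, take any frame with the $u_j$ in $B$ and the $\varphi_i$ in $A$, and apply independent uniform permutations of $B$ and $A$. After averaging over $N$, the result is a uniform frame of the same type. This holds for each member of any collection of frames, even when the same permutations are used for all of them. We are thus free to design the collection.

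The last ingredient says that $N$ detects the deficiency of $\mu$.

\begin{lem}\label{l-sub}
Let $X$ have law $\mu$ and be independent of $N$.
\begin{itemize}
\item[(1)] If $\mu$ is $\cL$-invariant, then $D(\mu)\le Cb^3L\,\E\delta_\mu(N)+4n/b$.
\item[(2)] For any $\mu$, $\PP\big(f(X)\ge2^{D_0},\ \Delta_\mu(X,N)<\Delta_0\big)\le1/L$.
\end{itemize}
\end{lem}

Lemmas \ref{l-good} and \ref{l-sub} are proved in Subsection \ref{ss-proofs}, as are Lemmas \ref{l-des1} and \ref{l-des2} below.

\subsection{Large deficiency}

Call $\xi\in\F^A$ \emph{balanced} if it has at least $\alpha n$ ones and at least $\alpha n$ zeros. For a list $\Phi$ of subsets of $A$, let $\beta_\Phi(\xi)$ be the average of $(-1)^{\xi\cdot\varphi}$ over $\varphi\in\Phi$. Set
\[
 k_1=\lceil(1-1/L)k\rceil,\quad R_1=\lceil2nL/k_1\rceil,\quad R_2=\lfloor n/b^{47}\rfloor.
\]

\begin{lem}\label{l-des1}
Fix a type with $k_1$ weights on each side, all in $[b^{14},b^{16}]$. There are lists $\cU_1,\dots,\cU_{R_1}$ of subsets of $B$ and lists $\Phi_1,\dots,\Phi_{R_2}$ of subsets of $A$ such that each $(\cU_r;\Phi_{r'})$ is a frame of this type and the following hold.
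\begin{itemize}
\item[(1)] Let $\cU$ be the concatenation of the $\cU_r$. Any $\lceil|\cU|/L\rceil$ members of $\cU$ span a subspace of $\F^B$ of codimension at most $\alpha n$.
\item[(2)] For every balanced $\xi$, $\prod_{r\le R_2}\beta_{\Phi_r}(\xi)^2\le(b^{80}/n)^{R_2}$.
\end{itemize}
\end{lem}

\begin{proof}[Proof of Proposition \ref{p-large}]
Let $J=b^{33}$. For each $j\le k$, draw $J$ independent uniform indices $i\le k$, and let $h$ be the product of the corresponding gates $\gc_{a_j,a'_i}$. This is a block with $\gamma=kJ\ge nb/2$. We claim that, for every $\mu$,
\begin{equation}\label{eq-claim}
 \Psi(\mu)\ge kJ\big(L\,\mu(f\ge2^{D_0})-C\log L\big).
\end{equation}
Since $\Psi\ge0$ and $\tau\le\gamma/(npL)$, the proposition follows from (\ref{eq-claim}) and Lemma \ref{l-comp}.

\emph{Step 1: reduction to a uniform frame.} On the event of Lemma \ref{l-good}, select the first $k_1$ good vectors in each list. By Hoeffding's inequality, with probability at least $1-1/n$, each selected $j$ has at least $J_1=\lfloor(1-2/L)J\rfloor$ draws among the selected $i$. Keep the first $J_1$ such draws. Condition on which draws are kept and on the values of all the others. By Lemma \ref{l-ent}(2), this can only decrease $I_\mu$ on average, and the known factors can be removed because they commute with the rest.

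For a frame, let $Z$ be the product over $j\le k_1$ of $J_1$ independent factors $\gc_{u_j,\varphi_i}$, with $i\le k_1$ uniform. Let $\psi$ be the average of $I_\mu(Z)$ over uniform frames of a given type. It suffices to prove, for every type as in Lemma \ref{l-des1}, that
\begin{equation}\label{eq-psi}
 \psi\ge k_1J_1\big(L\,\mu(f\ge2^{D_0})-C\log L\big).
\end{equation}

\emph{Step 2: a Fourier bound.} Take the lists of Lemma \ref{l-des1}, randomly permuted. Let $Z_*\in N$ be the sum of independent copies of $Z$, one for each frame $(\cU_r;\Phi_{r'})$. By Lemma \ref{l-ent}(1),
\begin{equation}\label{eq-Rfold}
 \E I_\mu(Z_*)\le R_1R_2\,\psi.
\end{equation}
The Fourier transform of $Z_*$ is
\[
 \widehat Z_*(\Xi)=\prod_{u\in\cU}\prod_{r\le R_2}\beta_{\Phi_r}(\Xi^Tu)^{J_1}.
\]
Call $\Xi$ exceptional if $\Xi^Tu$ is unbalanced for at least $|\cU|/L$ members $u$ of $\cU$. If $\Xi$ is not exceptional, then $|\widehat Z_*(\Xi)|^2\le2^{-Q}$, where
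\[
 Q=(1-1/L)R_1k_1R_2J_1(L-80\log b).
\]
Since $|\cU|=R_1k_1\le3nL$, we have $Q\le3n^2L^2/b^{14}\le\Delta_0/2$.

There are at most $2^{C\alpha n\log(1/\alpha)}$ unbalanced vectors. By Lemma \ref{l-des1}(1), an exceptional $\Xi$ is determined by a subset of $\cU$, by at most $n$ unbalanced values of $\Xi^T$ on a basis chosen from this subset, and by at most $\alpha n$ further values. So the number of exceptional matrices is at most
\[
 2^{3nL+C\alpha n^2\log(1/\alpha)+\alpha n^2}\le2^{\Delta_0/2}.
\]
By Parseval's identity, any probability density $F$ with respect to the uniform measure on a coset of $N$ satisfies
\begin{equation}\label{eq-L2}
 \|Z_**F\|_2^2\le2^{\Delta_0/2}+2^{-Q}\|F\|_2^2.
\end{equation}

\emph{Step 3: entropy.} The quantity $I_\mu(Z_*)$ is the $\mu$-average of the same quantity for the conditional laws on the cosets of $N$. On a coset, the conditional density is $2^{\Delta_\mu(\cdot,N)}\le|N|$. Split the conditional law according to the sets
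\[
 \{\Delta_\mu<\Delta_0\},\qquad\{\Delta_0+j\le\Delta_\mu<\Delta_0+j+1\},\quad j\ge0.
\]
There are at most $n^2$ nonempty parts. After normalization, a part of the second kind has a density $F$ with values in $[y,2y)$ on its support, for some $y\ge2^{\Delta_0}$. Its deficiency within the coset is at least $\log y$. By Jensen's inequality and (\ref{eq-L2}), the deficiency of $Z_**F$ is at most
\[
 \log\|Z_**F\|_2^2\le\log(3y2^{-Q}).
\]
So each such part gains at least $Q-2$ bits. By Lemma \ref{l-ent}(3) and Lemma \ref{l-sub}(2),
\[
 \E I_\mu(Z_*)\ge(Q-2)\big(\mu(f\ge2^{D_0})-1/L\big)-2L.
\]
Together with (\ref{eq-Rfold}), this gives (\ref{eq-psi}).
\end{proof}

\subsection{Small deficiency}

Here constant factors and powers of $L$ may be lost, but there must be no exceptional characters. Vectors of even weight do not detect the all-ones vector, so we keep only odd weights. Set $k_2=\lceil k/3\rceil$ and $R=\lceil nL/k_2\rceil$, and write $|\cdot|$ for the number of nonzero entries.

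\begin{lem}\label{l-des2}
Let $S$ be $A$ or $B$, and fix odd integers $v_1,\dots,v_{k_2}$ in $[b^{14},b^{16}]$. There is a list of $Rk_2$ subsets of $S$, formed of $R$ groups each having sizes $v_1,\dots,v_{k_2}$, such that the following hold.
\begin{itemize}
\item[(1)] Each member meets fewer than $L$ other members of its group.
\item[(2)] For every $y\in\F^S$, the proportion of members $u$ with $u\cdot y=1$ is at least $c\min\{1,b^{14}|y|/n\}$.
\end{itemize}
\end{lem}

\begin{proof}[Proof of Proposition \ref{p-small}]
Mark each pair $(j,i)$ independently with probability $\vartheta=D_2/(Rk_2)^2$; the marks form $\omega$. Let $h$ contain the gate of each marked pair independently with probability $1/2$. This is a block with $\gamma\asymp D_2/R^2$, and $\gamma\ge n\tau$. We claim that, whenever $f\le2^{D_1}$,
\begin{equation}\label{eq-claim2}
 \Psi(\mu)\ge c\,(RL)^{-2}\big(\E\delta_\mu(N)-2\big)_+.
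\end{equation}

On the event of Lemma \ref{l-good}, keep the first $k_2$ good vectors of odd weight in each list. By Lemma \ref{l-ent}(1), discarding the other factors can only decrease $I_\mu$. Fix the type. Let $\psi$ be the average of $I_\mu$ for the remaining block, over the marks and over uniform frames of this type.

Take lists $\cU$ in $B$ and $\Phi$ in $A$ from Lemma \ref{l-des2}, randomly permuted. Mark each pair in $\cU\times\Phi$ independently with probability $\vartheta$, and let $N'\le N$ be spanned by the marked elements $u\otimes\varphi$. By greedy coloring, each group in $\cU$ or $\Phi$ splits into at most $2L$ classes of disjoint sets. A class from $\cU$ together with a class from $\Phi$ is distributed as a part of a uniform frame of the fixed type. Both inequalities of Lemma \ref{l-ent}(1) now give
\begin{equation}\label{eq-N'}
 \E\delta_\mu(N')\le(2RL)^2\psi.
\end{equation}

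Let $q(\Xi)$ be the proportion of pairs in $\cU\times\Phi$ with $u^T\Xi\varphi=1$. We show that
\begin{equation}\label{eq-q}
 q(\Xi)\ge c\min\{1,b^{14}|\Xi|/n^2\}.
\end{equation}
By Lemma \ref{l-des2}(2) for $\cU$, $q(\Xi)$ is at least $c$ times the average over $\varphi$ of $\min\{1,b^{14}|\Xi\varphi|/n\}$. Call a row of $\Xi$ light if it has at most $n/b^{14}$ ones, and heavy otherwise.

If the light rows contain at least half of the ones, then Lemma \ref{l-des2}(2) for $\Phi$ shows that $|\Xi\varphi|$ has average at least $cb^{14}|\Xi|/n$. Since the minimum above is at least $|\Xi\varphi|/n$, (\ref{eq-q}) follows. Otherwise there are $s\ge|\Xi|/(2n)$ heavy rows. The number $Y\le s$ of heavy rows at which $\Xi\varphi$ is nonzero has average at least $cs$, and
\[
 \min\{1,b^{14}Y/n\}\ge(Y/s)\min\{1,b^{14}s/n\}.
\]
Again (\ref{eq-q}) follows.

Thus the character $\Xi$ is trivial on $N'$ with probability at most
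\[
 e^{-D_2q(\Xi)}\le e^{-cD_2}+e^{-cb^8|\Xi|}.
\]
The last term sums to at most $1$ over $\Xi\ne0$, since at most $n^{2s}$ matrices have $s$ ones. Hence, averaging over the marks, any probability density $F$ on a coset of $N$ satisfies
\[
 \E\|P_{N'}F\|_2^2\le2+e^{-cD_2}\|F\|_\infty.
\]
For the conditional density of $\mu$ we have $\|F\|_\infty\le2^{D_1}/P_Nf$, and the $\mu$-mean of $1/P_Nf$ is at most $1$. By Jensen's inequality,
\[
 \E\big[\delta_\mu(N)-\delta_\mu(N')\big]\le\log\big(2+e^{-cD_2}2^{D_1}\big)\le2.
\]
With (\ref{eq-N'}), this proves (\ref{eq-claim2}).

The bound $f_t\le2^{D_1}$ and $\cL$-invariance hold for all $t$. Combining (\ref{eq-claim2}), Lemma \ref{l-sub}(1) and Lemma \ref{l-comp} yields
\[
 \int_s^\infty\Big(D(\mu_t)-\frac{5n}b\Big)_+dt\le Cb^3L\,(RL)^2\,\frac{D_2}{R^2n}\,D(\mu_s)\le\frac{Cn}{b^2}D(\mu_s).
\]
The function $D(\mu_t)$ is decreasing. So, as long as it is at least $20n/b$, it is halved within time $Cn/b^2$. At most $2L$ halvings are needed.
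\end{proof}

\subsection{Proofs}\label{ss-proofs}

We now prove the four deferred lemmas.

\begin{proof}[Proof of Lemma \ref{l-good}]
Since $g^{-1}$ has the same law as $g$, we may follow two vectors, started at different sites, under the walk. Each site is hit at rate $2$. A gate joining an occupied site to an empty one increases the weight by one with probability $2p/3$, and otherwise leaves it unchanged.

Compare the two weights with independent Yule processes of rate $4p/3$, in which each individual chooses a uniform other site at rate $2$. The coupling succeeds, and the two supports stay disjoint, until a chosen site is already occupied. When $Y$ sites are occupied, this happens at rate at most $2Y^2/(n-1)$. At time $\tau$, each Yule process is geometric with mean $b^{15}$. So the coupling fails with probability at most $C\tau b^{30}/n$.

It follows that a given vector is not good with probability at most
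\[
 b^{-1}+e^{-b}+Ck\tau b^{30}/n=O(1/b).
\]
Markov's inequality gives the first assertion. A geometric variable is odd with probability at least $1/2$, and the coupling shows that the parities of two different vectors have covariance $O(\tau b^{30}/n)$. Chebyshev's inequality gives the second assertion.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l-sub}]
Let $N_1,\dots,N_s$ be any subgroups of the form of $N$, and let $U$ be the set of elementary gates covered by none of them. We first show that, for any $\mu$,
\begin{equation}\label{eq-fact}
 D(\mu)\le Cb^3\Big(\sum_{j\le s}\delta_\mu(N_j)+|U|\Big)+2\delta_\mu(\cL)+\frac{3n}b.
\end{equation}

Call a set of elementary gates \emph{compatible} if it uses at most one vector at each site. Such a set generates an abelian group. This group is the product of subgroups of $N_1,\dots,N_s$ and of at most $|U|$ groups of order two. By Lemma \ref{l-path}, it suffices to obtain a law of density at most $8^{n/b}$ as a product of uniform elements of two subgroups of $\cL$ and of $Cb^3$ groups generated by compatible sets.

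Let $T^+$ be the group of maps $y\mapsto y+\sum_{i,j}s_{ij}\langle y,\sZ_i\rangle\sZ_j$ with $(s_{ij})$ symmetric, and define $T^-$ in the same way with $\sX$. Each has order $2^{n(n+1)/2}$, and is the direct product of a subgroup of $\cL$ and a group generated by a compatible set.

Divide the sites into intervals with lengths in $[b,2b)$. Let $U^+,U^-$ be the corresponding upper and lower block unitriangular subgroups of $\cM$, and let $\cM_0$ be the block diagonal subgroup. The multiplication map from $T^-\times U^-\times\cM_0\times U^+\times T^+$ to $G$ is injective. Since $|\mathrm{GL}_r(\F)|\ge2^{r^2}/4$ and $|G|\le2^{2n^2+n}$, its image has $\pi$-measure at least $4^{-n/b}$.

Repeated bisection of the list of intervals writes $U^\pm$ as an iterated semidirect product of $O(L)$ groups generated by compatible sets. For $\cM_0$, choose a uniform elementary matrix in each diagonal block, and multiply by a uniform element of the group that these generate. This performs a lazy step of the walk (a) independently in each block. After $Cb^3$ steps, each block has density at most $2$, so the density on $\cM_0$ is at most $2^{n/b}$. This proves (\ref{eq-fact}).

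A random $N$ covers a given elementary gate with probability at least $1/18$. For (1), take $s=\lceil CL\rceil$ independent copies of $N$, so that $\E|U|\le1$, and note that $\delta_\mu(\cL)=0$.

For (2), suppose that the probability exceeds $1/L$. Let $E_0$ be the set of $y$ such that $f(y)\ge2^{D_0}$ and $\PP(\Delta_\mu(y,N)<\Delta_0)\ge1/(2L)$. Then $\mu(E_0)\ge1/(2L)$. Suppose that $E_j\subset E_0$ and $N_1,\dots,N_j$ have been chosen, and that the set $U_j$ of uncovered gates has more than $n^{3/2}$ elements.

With probability at least $1/(4L)$, the set $E_j\cap\{\Delta_\mu(\cdot,N)<\Delta_0\}$ has mass at least $\mu(E_j)/(4L)$. Each gate shares a site with $O(n)$ others, and the covering events of two gates on disjoint pairs have covariance $O(1/n)$. By Chebyshev's inequality, $N$ covers at least $|U_j|/36$ gates of $U_j$ with probability $1-O(n^{-1/2})$. Choose $N_{j+1}$ with both properties, and let $E_{j+1}$ be the corresponding intersection.

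After $s\le CL$ steps, we have $|U_s|\le n^{3/2}$ and $\mu(E_s)\ge2^{-CL^2}$. Let $\mu'$ be $\mu$ conditioned on $E_s$. Then $D(\mu')\ge D_0$ and, by Jensen's inequality,
\[
 \delta_{\mu'}(N_j)=\E_{\mu'}\Delta_\mu(\cdot,N_j)+\E_{\mu'}\log\frac{P_{N_j}f}{P_{N_j}(f\mathbf 1_{E_s})}\le\Delta_0+\log\frac1{\mu(E_s)}.
\]
Applying (\ref{eq-fact}) to $\mu'$ gives $D_0\le Cb^3(L\Delta_0+n^{3/2})+Cn=o(D_0)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l-des1}]
Choose all lists independently and uniformly, subject to disjointness within each list.

(1) Reveal the members of $\cU$ one at a time. Given the past, the next member $u$ is a uniform subset of prescribed size among the coordinates not yet used in its list. At most $kb^{16}\le\alpha n/2$ coordinates have been used.

Let $F$ be a subspace of codimension greater than $\alpha n$. There is a set $S$ of more than $\alpha n$ coordinates that supports no nonzero vector of $F$. Given $u\setminus S$, at most one value of $u\cap S$ puts $u$ in $F$. At least $\alpha n/2$ coordinates of $S$ are available, so
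\[
 \PP(u\in F\,|\,\text{past})\le(1-\alpha/2)^{b^{14}}+\frac2{\alpha n}\le n^{-1/2}.
\]

Let $s=\lceil|\cU|/L\rceil\ge2n$. Suppose that $s$ given members span a subspace of codimension greater than $\alpha n$. Then at least $s/2$ of them lie in the span of their predecessors among these $s$ members, and this span also has codimension greater than $\alpha n$. This has probability at most $2^sn^{-s/4}$. There are at most $(eL)^s$ choices of the $s$ members, so (1) holds with probability $1-o(1)$.

(2) Let $q=\lceil n/R_2\rceil\le2b^{47}$ and let $\xi$ be balanced. The union $S$ of $j\le2q$ distinct members of a list $\Phi$ is a uniform subset of $A$, of a size $s$ between $jb^{14}$ and $2qb^{16}$. Generate $S$ by drawing $s$ disjoint pairs of coordinates and choosing one coordinate from each pair. Given the pairs, $(-1)^{\xi\cdot S}$ has mean zero if $\xi$ takes both values on some pair. Each successive pair has this property with conditional probability at least $\alpha/2$. Hence
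\[
 \big|\E(-1)^{\xi\cdot S}\big|\le(1-\alpha/2)^s\le k^{-j}.
\]

Expanding the power, we see that $\E\beta_\Phi(\xi)^{2q}$ is at most the $2q$-th moment of the average of $k_1$ independent signs of mean $1/k$. By Hoeffding's inequality, this moment is at most $(Cq/k)^q$. Therefore
\[
 \E\sum_{\xi\text{ balanced}}\ \prod_{r\le R_2}\beta_{\Phi_r}(\xi)^{2q}\le2^n(Cq/k)^{qR_2}\le(2Cq/k)^{qR_2}.
\]
Some choice of the lists does no worse than the mean, and $2Cq/k\le b^{80}/n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l-des2}]
Choose all members independently and uniformly with the prescribed sizes. Two of them meet with probability at most $3b^{32}/n\le3/k$. So a given member meets at least $L$ others in its group with probability at most $3^{\lceil L\rceil}/\lceil L\rceil!=o(n^{-2})$. Thus (1) holds with probability $1-o(1)$.

Let $u$ have odd size $v$, and let $\rho=|y|/|S|$. Write $Y$ for the number of ones of $y$ in $u$. If $v\rho\le1/2$, then
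\[
 \PP(Y=1)\ge\E Y-\E Y(Y-1)\ge v\rho/2.
\]
If $v\rho>1/2$, comparison with sampling with replacement gives
\[
 \PP(Y\text{ is odd})=\frac{1-(1-2\rho)^v}2+O(v^2/n)\ge c,
\]
where we used that $v$ is odd when $\rho>1/2$. In both cases, $\PP(u\cdot y=1)\ge c\min\{1,b^{14}|y|/n\}$.

There are at least $nL$ members. By Chernoff's bound, (2) fails for a given $y\ne0$ with probability at most $e^{-cnL}+e^{-cb^{14}L|y|}$. The sum over $y$ is $o(1)$.
\end{proof}

\section{Homogeneous spaces and limit profiles}

\begin{proof}[Proof of Theorems \ref{t-group} and \ref{t-hom}]
Let $G$ act transitively on $\Omega_n$, and let $\Gamma$ be the stabilizer of the starting point. Let $\mu$ be uniform on $\Gamma$. The law $\mu K^m$ is constant on each coset $g\Gamma$, so $d_{\TV}(\mu,m)$ equals the distance to equilibrium of the walk on $\Omega_n$. The density of $\mu$ equals $|\Omega_n|$ on its support. Apply Theorem \ref{t-main}(1) with $x=\log|\Omega_n|$, and Theorem \ref{t-main}(2) with $x=\log|\Omega_n|-1$. Uniformly in the starting point, the mixing time is
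\[
 \frac{\log|\Omega_n|}{p\log n}\left(1+O\left(\frac{\log\log n}{\log n}\right)\right)+O\left(\frac{n^2}{(\log n)^\kappa}\right).
\]
For Theorem \ref{t-hom}, take $\kappa=\max\{2,a+2\}$. For Theorem \ref{t-group}, take $\Omega_n=G$ and $\kappa=2$.
\end{proof}

Up to signs, a stabilizer code with $n-s$ logical qubits is a totally isotropic subspace of $V$ of dimension $s$. By Witt's theorem, $G$ is transitive on these subspaces. Their number is
\[
 \prod_{i=0}^{s-1}\frac{2^{2n-2i}-1}{2^{i+1}-1}=2^{2ns-3s^2/2+O(n)}.
\]

\begin{cor}\label{c-codes}
Fix $\rho\in[0,1)$. The walk on stabilizer codes with $\lfloor\rho n\rfloor$ logical qubits has a total variation cutoff at time
\[
 \frac{(1-\rho)(1+3\rho)}2\cdot\frac{n^2}{p\log n}.
\]
In particular, the walk on stabilizer states has a cutoff at time $n^2/(2p\log n)$.
\end{cor}

\begin{rem}
Suppose that each gate is lifted uniformly to the two-qubit Clifford group modulo phases. Once every site has been used, the law of the circuit is invariant under the Pauli group. Restoring the Pauli part therefore changes the distance by at most $n(1-2/n)^m$. So Theorem \ref{t-group} holds on the Clifford group modulo phases, and Corollary \ref{c-codes} holds with signs.
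\end{rem}

Theorem \ref{t-main} also describes the convergence when there is no cutoff.

\begin{thm}\label{t-profile}
For each $n$, let $X_n$ have law $\mu_n$ on $G$, with density $f_n$. Assume that $n^{-2}\log f_n(X_n)$ converges in distribution to $Y$. Then, for every $a>0$ with $\PP(Y=a)=0$,
\[
 \lim_{n\ra\infty}d_{\TV}\Big(\mu_n,\Big\lfloor\frac{an^2}{p\log n}\Big\rfloor\Big)=\PP(Y>a).
\]
If $\PP(Y>0)>0$, the family started from $\mu_n$ has a cutoff if and only if $Y$ is constant.
\end{thm}
\begin{proof}
Apply Theorem \ref{t-main} with $x=(a\pm\eta)n^2$ and let $\eta\ra0$. The criterion follows from the limit and the monotonicity of $d_{\TV}(\mu_n,\cdot)$.
\end{proof}

For example, let $\mu_n$ be the average of a point mass and of the uniform measure on the stabilizer of a Lagrangian subspace. The limit profile then drops from $1$ to $1/2$ at $a=1/2$, and from $1/2$ to $0$ at $a=2$.

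\begin{rem}
The cutoffs in Theorems \ref{t-group} and \ref{t-hom} also hold for the semigroup $e^{-t(I-K)}$, at the same times. The upper bound follows by averaging over the number of steps, and the lower bound from Lemma \ref{l-count}. By the comparison theorem of Chen and Saloff-Coste \cite[Theorem 1.1]{CSal13}, the lazy walk $\delta I+(1-\delta)K$ then has a cutoff for each $\delta\in(0,1)$, with the time divided by $1-\delta$.
\end{rem}

\begin{rem}
The argument does not identify the optimal cutoff window, and it does not give a cutoff on homogeneous spaces smaller than those in Theorem \ref{t-hom}. The assumption $p_0>0$ is used in Lemma \ref{l-gap} and Proposition \ref{p-small}. It excludes the case in which every entangling gate contains a swap.
\end{rem}

\end{document}
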